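\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{main}{Main Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\e{\varepsilon}
\def\Hn{\mathcal H^{n}}
\def\cE{\mathcal E}
\def\cD{\mathcal D}
\def\cO{\mathcal O}
\def\wto{\rightharpoonup}
\def\res{\lfloor}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\dist}{dist}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}
\begin{center}
{\LARGE\bf Unconditional convergence of a\\ Kobayashi--Warren--Carter type system\\[0.5ex] to multiphase mean curvature flow}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
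\end{center}
\bigskip

\noindent{\bf Abstract.}
We study the Kobayashi--Warren--Carter model of grain boundaries in dimensions two and three, with a kinetic coefficient inversely proportional to the orientation gradient. For every initial polycrystal with finitely many orientations we construct a global weak solution. We then prove that, as the interface width tends to zero, weak solutions of bounded energy subconverge for all times to a multiphase mean curvature flow in the sense of Brakke. Its density is a finite sum of misorientation-dependent surface tensions, which may follow the Read--Shockley law. We assume neither convergence of the energies nor regularity of the limit, so junctions and topological changes are included. Finally, for finitely valued Dirichlet data, we show that local minimizers of the free-energy are polycrystals and that they subconverge to stationary varifolds.

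\section*{Introduction}

Let $N\in\{2,3\}$, $n:=N-1$ and $0<\e\le1$. Let $\T=\R^N/\ell\mathbb Z^N$ be a flat torus, and let $Q:=(0,\infty)\times\T$. The subject of this paper is the following system.
\medskip

(S)$_\e$:
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
\e\partial_t\eta-\e\Delta\eta+\dfrac{\eta-1}{\e}+\alpha'(\eta)|D\theta|=0 &\text{in }Q,\\[2ex]
\dfrac{\alpha(\eta)}{|D\theta|}\,\partial_t\theta-\dv\Bigl(\alpha(\eta)\dfrac{D\theta}{|D\theta|}\Bigr)=0&\text{in }Q,\\[2ex]
\eta(0)=\eta_0,\quad\theta(0)=\theta_0&\text{in }\T.
\end{array}\right.
\end{equation}
It is a gradient flow of the free-energy of Kobayashi, Warren and Carter \cite{KWC},
\begin{equation}\label{energy}
\mathcal F^\e(\eta,\theta):=\int\Bigl(\frac\e2|\nabla\eta|^2+\frac{(\eta-1)^2}{2\e}\Bigr)dx+\int\alpha(\eta)|D\theta|.
\end{equation}
Here $\theta$ is the orientation of the lattice, $\eta\in[0,1]$ is the degree of order, and $\e$ is the width of a grain boundary. The model is meant to describe grain growth with two scalar fields, however many grains there are. For small $\e$ the boundaries should move by mean curvature, carry a tension that depends on the misorientation, and meet at the angles given by Herring's force balance.

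Most of the rigorous theory concerns a bounded kinetic coefficient $\alpha_0(\eta)$ in front of $\partial_t\theta$. Global solutions were obtained in \cite{MS,MSW17}. Moll, Shirakawa and Watanabe \cite{MSW} treated Dirichlet data, described one-dimensional and radial steady states, and named the stability of polycrystalline structures as a further goal. The $\Gamma$-limit of \eqref{energy} is known \cite{ABS,GOSU}. With a bounded coefficient, however, sharp boundaries cannot migrate, because a finitely valued $\theta$ with $\partial_t\theta\in L^2$ is constant in time. The singular limit found in \cite{GKKOSU} is accordingly a fractional time equation. Motion by curvature was derived formally by Lobkovsky and Warren \cite{LW}, for an energy with an additional term $|\nabla\theta|^2$. They observed that the kinetic coefficient must be singular inside the grains, which otherwise rotate infinitely fast. Coefficients that are large where $|\nabla\theta|$ is small are used for this reason in \cite{WKLC}. Our choice $\alpha(\eta)/|D\theta|$ is of this kind. It moves each level set of $\theta$ by weighted mean curvature, as Shah \cite{Shah} proposed for the same type of energy in image segmentation.

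For the scalar Allen--Cahn equation, global convergence to Brakke's flow \cite{Bra} is due to Ilmanen \cite{Ilm}, and integrality of the limit to Hutchinson and Tonegawa \cite{HT,Ton}. For systems, the results of \cite{LS} assume convergence of the energies, and those of \cite{FM} hold while a smooth limit exists. The first unconditional global theorem was obtained recently by Laux and Takasao \cite{LT}, in all dimensions. They use one field for each phase and a coupling of lower order, and all their surface tensions are equal, as in the existence theorems \cite{KT,ST}. In \eqref{sys} the coupling is of leading order and determines the tensions.

We address the following issues:
\begin{description}
\item[issue $\sharp1$)] the global solvability of (S)$_\e$ for polycrystalline data;
\item[issue $\sharp2$)] the limit $\e\downarrow0$, through junctions and topological changes;
\item[issue $\sharp3$)] the structure of the locally minimizing steady states of the Dirichlet problem of \cite{MSW}.
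\end{description}
The answers are, briefly:
\begin{description}
\item[(Main Theorem 1)] global weak solutions exist;
\item[(Main Theorem 2)] they subconverge to a rectifiable Brakke flow that transports the grains, with density quantized by a tension $\sigma$ depending on the misorientation;
\item[(Main Theorem 3)] local minimizers use only the orientations of the boundary datum, and subconverge to stationary varifolds with the same quantization.
\end{description}
To our knowledge, Main Theorem 2 is the first unconditional, global curvature limit for a phase-field model with misorientation-dependent tensions.

The main difficulty is equipartition of energy. In the scalar theory it follows from Modica's inequality and a monotonicity formula, and we have neither. We use instead that $1-\eta$ is, up to a controlled error, the Yukawa potential of a positive measure carried by the grain boundaries. Hence these attract one another, and the indefinite stress of $\eta$ can be replaced by a positive semidefinite one. Serre's inequality \cite{Ser} for positive stresses then gives compactness and rectifiability. A positive stress with bounded divergence is tangential to the limit surface, and this forces the boundaries to be flat on the scale $\e$.

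Sections 1 and 2 contain the notation and the Main Theorems. Section 3 states two auxiliary Theorems, which are proved in Section 5 from the Lemmas of Section 4. Section 6 treats the evolution and Section 7 the steady states.

\section{Preliminaries}

\noindent\underline{\textit{Basic notations.}}
We write $x=(x',x_N)$ and $\Pi:=\{x_N=0\}$, and $P_\Pi$ is the orthogonal projection onto $\Pi$. Balls in $\R^N$ and $\R^n$ are denoted by $B_r$ and $B_r'$. For a unit vector $\xi$, $\pi_\xi$ is the projection onto $\xi^\perp$. The symbol $\wto$ denotes local weak-$*$ convergence of measures, and $\lambda(\varphi):=\int\varphi\,d\lambda$. Objects on $\T$ are identified with periodic objects on $\R^N$.
\medskip

\noindent\underline{\textit{Notations in geometric measure theory (cf.\ \cite{AFP}).}}
A \emph{rectifiable measure} is a Radon measure $m=\vartheta\Hn\res M$, where $M$ is countably $n$-rectifiable and $\vartheta>0$. Its unit normal is $\nu$, and $P:=I-\nu\otimes\nu$. A \emph{varifold} is a positive Radon measure in the variables $(x,P)$, where $P$ ranges over the orthogonal projections onto hyperplanes. We write $\var(m)$ for the image of $m$ under $x\mapsto(x,P(x))$. For $z\in H^1$, $\var[z]$ is the image of $|\nabla z|^2dx$ under $x\mapsto(x,I-\nabla z\otimes\nabla z/|\nabla z|^2)$. For $\theta\in BV$, $[\theta]:=|\theta^+-\theta^-|$ on the jump set, and $[\theta]:=0$ elsewhere.

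Functions in $H^1$ are identified with their precise representatives, which are defined $\Hn$-a.e. If a positive measure $f\ll\Hn$ belongs to $H^{-1}_{\rm loc}$, its action on a compactly supported $w\in H^1$ is $\int w\,df$, as one sees by truncation and mollification.
\medskip

\noindent\underline{\textit{Kernels.}}
We fix a smooth, radially nonincreasing mollifier $J$ that is positive exactly on $B_1$. We put $J_\kappa:=\kappa^{-N}J(\cdot/\kappa)$, and $J_0$ is the Dirac mass. The fundamental solution $K$ of $-\Delta+1$ is radial, positive and exponentially decaying, and $-K'(r)\ge c\,re^{-2r}$. The fundamental solution of $L_\e:=-\e\Delta+\e^{-1}$ is $K_\e:=\e^{-n}K(\cdot/\e)$.

For a radially nonincreasing kernel $k$ and a measure $F\ge0$, we define a matrix-valued measure $R[k,F]$ by
\begin{equation}\label{rods}
\int\Phi:dR[k,F]:=\frac12\iint\frac{|k'(|z|)|}{|z|}\int_0^1\Phi(y+sz)z\cdot z\,ds\,dF(x)\,dF(y),\qquad z=x-y.
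\end{equation}
This is the stress of a pair interaction, as in Irving and Kirkwood \cite{IK}. We use it when $k=K_\e$ and $F\in C_c^\infty$, and when $k=J_\kappa*J_\kappa*K$, $\kappa>0$, and $F$ is periodic. For $\Phi=\nabla X$ the inner integral equals $(X(x)-X(y))\cdot z$. Hence
\begin{equation}\label{rods2}
R[k,F]\ge0\quad\text{and}\quad\dv R[k,F]=F\,\nabla(k*F).
\end{equation}

We shall use the following known results.
\begin{description}
\item[(Fact 1)] \cite[Theorem 2.3]{Ser} If $A\in C_c^\infty(\R^2;\R^{2\times2})$ is symmetric and positive semidefinite, then $\int\det A\,dx\le C\|\dv A\|_{L^1}^2$.
\item[(Fact 2)] (Besicovitch--Federer, \cite[Theorem 18.1]{Mat}) If a Borel set $E$ is purely $n$-unrectifiable and $\Hn(E)<\infty$, then $\Hn(\pi_\xi E)=0$ for a.e.\ $\xi$.
\item[(Fact 3)] \cite[Theorem 2.34 and Example 2.36]{AFP} Let $0\le\lambda_j\wto\lambda$ and $\sup_j\int|w_j|^2d\lambda_j<\infty$. Along a subsequence, $w_j\lambda_j\wto w\lambda$, and $\int\varphi|w|^2d\lambda\le\liminf\int\varphi|w_j|^2d\lambda_j$ for lower semicontinuous $\varphi\ge0$.
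\item[(Fact 4)] \cite[Theorems 4.1 and 5.1, Proposition 4.9]{RS} Let $W(s):=18s^2(1-s)^2$, so that $\int_0^1\sqrt{2W}=1$. Let $z^\delta\in C^2(\T)$ and $\lambda^\delta:=(\frac\delta2|\nabla z^\delta|^2+\frac1\delta W(z^\delta))dx$. Suppose that $\lambda^\delta(\T)+\frac1\delta\int(\delta\Delta z^\delta-\frac1\delta W'(z^\delta))^2dx$ is bounded as $\delta\downarrow0$. Then, along a subsequence, $\lambda^\delta$ converges to a rectifiable measure $\lambda$ with integer multiplicity, $\delta\var[z^\delta]\wto\var(\lambda)$, and $\frac\delta2|\nabla z^\delta|^2-\frac1\delta W(z^\delta)\to0$ in $L^1$.
\end{description}

\section{Main Theorems}

We make the following assumptions.
\begin{itemize}
\item[(A1)] $\alpha\in C^2([0,1])$ is convex, $\alpha(0)>0$, $\alpha'(0)=0$, and $\alpha'>0$ on $(0,1]$. We extend $\alpha$ to a $C^1$ function on $\R$ that is affine on $(-\infty,0]$ and on $[1,\infty)$.
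\item[(A2)] $\cO=\{\gamma_0<\dots<\gamma_q\}$ is a finite set of orientations, with gaps $c_i:=\gamma_i-\gamma_{i-1}$. We denote by $\Lambda$ the set of nonempty finite sums of gaps, with repetitions allowed.
\item[(A3)] $\eta_0\in H^1(\T)$, $0\le\eta_0\le1$, and $\theta_0\in BV(\T;\cO)$.
\end{itemize}
The set $\Lambda$ is locally finite and has a positive minimum. A \emph{$\Lambda$-measure} is a rectifiable measure with multiplicity in $\Lambda$. An example is $|D\theta_0|$. The surface tension for the misorientation $a\ge0$ is
\begin{equation}\label{sigma}
\sigma(a):=\min_{0\le d\le1}\bigl\{(1-d)^2+a\,\alpha(d)\bigr\}.
\end{equation}
The minimizer $d(a)$ solves $2(1-d)=a\alpha'(d)$. The function $\sigma$ is increasing, concave and subadditive, and $\alpha(0)a\le\sigma(a)\le\alpha(1)a$.

\begin{rem}\label{examples}
The choice $\alpha(\eta)=\eta^2/2+\delta_0$ of \cite{MSW}, with $\delta_0>0$, gives $\sigma(a)=a/(2+a)+\delta_0a$. For $0<b_0<b_1<1$, one can also satisfy (A1) with $\alpha(\eta)=-2\log(1-\eta)$ on $[1-\sqrt{b_1},1-\sqrt{b_0}]$. Then $\sigma(a)=a(1-\log a)$ on $[b_0,b_1]$, which is the Read--Shockley law.
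\end{rem}

\noindent\underline{\textit{Additional notations.}}
We always write $u:=1-\eta$. For a $\Lambda$-measure $m$ we set
\begin{gather*}
E[u]:=\frac\e2|\nabla u|^2+\frac{u^2}{2\e},\qquad S[u]:=E[u]I-\e\nabla u\otimes\nabla u,\qquad f:=\alpha'(\eta)m,\\
\mu:=E[u]\,dx+\alpha(\eta)m,\qquad T:=S[u]\,dx+\alpha(\eta)Pm.
\end{gather*}
Thus $\mu$ is the energy and $T$ is the stress. For $u\in H^2_{\rm loc}$ we have $\dv S[u]=(L_\e u)\nabla u$.

\begin{defn}[Configurations]
Let $U$ be open, let $u\in H^1_{\rm loc}(U)$ with $0\le u\le1$, and let $m$ be a $\Lambda$-measure in $U$. We call $[u,m]$ an \emph{$\e$-configuration} if
\begin{equation}\label{config}
L_\e u=f-g\quad\text{and}\quad\dv T=h\quad\text{in }U,
\end{equation}
for some $g\in L^2_{\rm loc}(U)$ and some vector-valued Radon measure $h$, called the \emph{residuals}. We put $\cE:=\mu+|h|+\e^{-1}g^2dx$.
\end{defn}

\begin{defn}[Solutions to (S)$_\e$]
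A quadruple $[\eta,\theta,m,v]$ is a \emph{weak solution} if the following conditions hold.
\begin{itemize}
\item[(S0)] $u\in L^\infty(0,\infty;H^1(\T))$, $\partial_tu\in L^2(Q)$ and $0\le u\le1$. The function $\theta$ is $\cO$-valued and belongs to $C([0,\infty);L^1(\T))\cap BV_{\rm loc}(Q)$. The initial data are attained. The family $(m_t)$ is a measurable family of $\Lambda$-measures with $|D\theta(t)|\le m_t$ for a.e.\ $t$. The velocity $v\in L^2(m_t\,dt)^N$ satisfies $Pv=0$.
\item[(S1)] For a.e.\ $t$, $[u(t),m_t]$ is an $\e$-configuration with residuals
\[
g=\e\partial_tu,\qquad h_t=\alpha(\eta)v\,m_t-\e\partial_tu\nabla u\,dx.
\]
\item[(S2)] $\partial_t\theta+v\cdot D\theta=0$ as measures in $Q$.
\item[(S3)] The energy measures $\mu_t$, defined for a.e.\ $t$, extend to all $t\ge0$ in such a way that $\mu_0=E[u_0]dx+\alpha(\eta_0)|D\theta_0|$ and
\begin{equation}\label{lei}
\mu_t(\varphi(t))-\mu_s(\varphi(s))\le\int_s^t\bigl(\mu_\tau(\partial_t\varphi)+h_\tau(\nabla\varphi)-\cD_\tau(\varphi)\bigr)d\tau
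\end{equation}
for all $0\le s<t$ and $0\le\varphi\in C^1(\overline Q)$. Here $\cD_t:=\e(\partial_tu)^2dx+\alpha(\eta)|v|^2m_t$.
\end{itemize}
\end{defn}

\begin{rem}
Let $\eta$ and $\theta$ be smooth with $\nabla\theta\neq0$, and take $m=|\nabla\theta|dx$, $\nu=\nabla\theta/|\nabla\theta|$ and $v=-\partial_t\theta\,\nu/|\nabla\theta|$. The first equation of \eqref{sys} gives $\dv T=-\dv(\alpha(\eta)\nu)\nabla\theta-\e\partial_tu\nabla u$. So the identities in (S1) are equivalent to the equations in \eqref{sys}, and \eqref{lei} holds with equality. The formulation through $T$ avoids multiplying $|D\theta|$ by $\nabla\eta$, which jumps across the grain boundaries.
\end{rem}

\begin{main}[Global existence]\label{M1}
Under (A1)--(A3), the system (S)$_\e$ has a weak solution.
\end{main}

\begin{main}[Sharp-interface limit]\label{M2}
Assume (A1) and (A2). Let $\e_j\downarrow0$, and let $[\eta^j,\theta^j,m^j,v^j]$ be any weak solutions to (S)$_{\e_j}$ with $\sup_j\mathcal F^{\e_j}(\eta_0^j,\theta_0^j)<\infty$. Then, along a subsequence, $\mu_t^j\wto\mu_t$ for every $t\ge0$, and $\theta^j\to\theta$ in $C_{\rm loc}([0,\infty);L^1(\T))$ with $\theta\in BV_{\rm loc}(Q;\cO)$. Moreover:
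\begin{itemize}
\item[(B1)] (Equipartition) $\frac{\e_j}2|\nabla\eta^j|^2-\frac1{2\e_j}(\eta^j-1)^2\to0$ in $L^1_{\rm loc}(\overline Q)$.
\item[(B2)] (Quantization) For a.e.\ $t$, $\mu_t=\Theta\,\Hn\res M_t$ is rectifiable, $M_t$ contains the jump set of $\theta(t)$, and at $\Hn$-a.e.\ point of $M_t$ there are $I\geq1$ and $a_1,\dots,a_I\in\Lambda$ such that
\begin{equation}\label{quant}
\Theta=\sigma(a_1)+\dots+\sigma(a_I),\qquad a_1+\dots+a_I\ge[\theta(t)].
\end{equation}
In particular, $\mu_t\ge\sigma([\theta(t)])\Hn$.
\item[(B3)] (Brakke flow) There is $H\in L^2(\mu_t\,dt)^N$ such that $\dv(P\mu_t)=H\mu_t$ and $PH=0$ for a.e.\ $t$. For all $0\le s<t$ and $0\le\varphi\in C^1(\overline Q)$,
\[
\mu_t(\varphi(t))-\mu_s(\varphi(s))\le\int_s^t\!\!\int\bigl(\partial_t\varphi+H\cdot\nabla\varphi-\varphi|H|^2\bigr)d\mu_\tau\,d\tau.
\]
\item[(B4)] (Motion of the grains) $\partial_t\theta+H\cdot D\theta=0$ as measures in $Q$.
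\end{itemize}
\end{main}

\begin{cor}
For every $\theta_0\in BV(\T;\cO)$ one can choose $\eta_0^j$ so that, with $\theta^j_0=\theta_0$, the limit has $\mu_0=\sigma([\theta_0])\Hn$. Thus every such polycrystal is the initial datum of a global flow satisfying (B2)--(B4). This includes the Read--Shockley tensions of Remark \ref{examples}.
\end{cor}

\begin{rem}
By (B3), the first variation of $\mu_t$ has no singular part for a.e.\ $t$. If smooth sheets with constant densities $\Theta_i$ meet along a junction with conormals $\tau_i$, this is Herring's condition $\sum\Theta_i\tau_i=0$. By (B2) and (B4), the flow cannot vanish suddenly while grain boundaries remain. As in \cite{Ilm,LT}, we claim neither uniqueness nor multiplicity one: we do not exclude $m_t\ne|D\theta(t)|$ or $\Theta>\sigma([\theta(t)])$. Other kinetic coefficients, and grain rotation, are not covered.
\end{rem}

Finally, let $\Omega\subset\R^N$ be a bounded domain with smooth boundary $\Gamma$, and let $\gamma:\Gamma\to\cO$ be measurable. As in \cite{MSW}, we impose the Dirichlet condition through
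\[
\mathcal F^\e_\gamma(\eta,\theta):=\int_\Omega E[u]\,dx+\int_\Omega\alpha(\eta)\,d|D\theta|+\int_\Gamma\alpha(\eta)|\theta-\gamma|\,d\Hn,
\]
defined for $\eta\in H^1(\Omega;[0,1])$ and \emph{real-valued} $\theta\in BV(\Omega)\cap L^\infty(\Omega)$. The next result does not involve a kinetic coefficient.

\begin{main}[Local minimizers]\label{M3}
Assume (A1) and (A2). Let $[\eta^\e,\theta^\e]$ be local minimizers of $\mathcal F_\gamma^\e$ for the topology of $L^2(\Omega)^2$. Then $\theta^\e\in\cO$ a.e., and the energies are bounded independently of $\e$. Along a subsequence $\e\downarrow0$, $\theta^\e\to\theta$ in $L^1(\Omega)$, and the energy measures converge in $\Omega$ to a rectifiable measure $\mu$ with $\dv(P\mu)=0$. The pair $[\mu,\theta]$ satisfies the conclusions of (B2).
\end{main}

\section{Approximating problem and time slices}

The change of variables $(t,x)\mapsto(t/\e^2,x/\e)$ reduces Main Theorem \ref{M1} to the case $\e=1$, on a larger torus. We approximate that problem by mollifying the coupling. For $0<\kappa<1$ we put
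\begin{equation}\label{moll}
\beta:=\alpha(1-J_\kappa*u),\qquad f:=\alpha'(1-J_\kappa*u)\,m,\qquad
r_t(\varphi):=\int\partial_tu\,\bigl(\varphi\,J_\kappa*f-J_\kappa*(\varphi f)\bigr)dx,
\end{equation}
and we define $\mu_t$, $h_t$ and $\cD_t$ with $\beta$ in place of $\alpha(\eta)$. Note that $r_t(1)=0$.

\begin{thm}[Approximating solutions]\label{T1}
Assume (A1)--(A3), $\e=1$ and $0<\kappa<1$. There is a quadruple that satisfies (S0), except possibly for $u\le1$, and (S3), with $r_\tau(\varphi)$ added to the integrand in \eqref{lei}. For a.e.\ $t$ it solves
\begin{equation}\label{AP}
\partial_tu-\Delta u+u=J_\kappa*f,\qquad\dv(\beta Pm)=\beta v\,m-f\,\nabla(J_\kappa*u).
\end{equation}
Furthermore, with $C$ depending only on $\alpha(0)$ and an upper bound for $\mu_0(\T)$,
\begin{equation}\label{thetat}
\Bigl|\int_Q\theta\,\partial_t\varphi\,dx\,dt\Bigr|\le C\|\varphi\|_{L^2(m_tdt)}\quad\text{for all }\varphi\in C_c^1(Q).
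\end{equation}
\end{thm}

Main Theorems \ref{M2} and \ref{M3} rest on a statement about a single time slice.

\begin{thm}[Limits of configurations]\label{T2}
Let $\e_j\downarrow0$, and let $[u_j,m_j]$ be $\e_j$-configurations in an open set $U\subset\R^N$, with $\cE_j$ locally bounded. Suppose that $\mu_j\wto\mu$ and $m_j\wto m$. Then $m=\vartheta\Hn\res M$ and $\mu=\Theta\Hn\res M$ are rectifiable,
\[
T_j\wto P\mu,\qquad\text{and}\qquad\e_j|\nabla u_j|^2-E[u_j]\to0\ \text{ in }L^1_{\rm loc}(U).
\]
At $\Hn$-a.e.\ point of $M$ there are $a_1,\dots,a_I\in\Lambda$ with $\Theta=\sum\sigma(a_i)$ and $\vartheta\le\sum a_i$.
\end{thm}

\section{Auxiliary lemmas}

The first two Lemmas are known, and we include their short proofs. The second is a form of Allard's strong constancy lemma \cite{All}.

\begin{lem}\label{tangent}
Let $Z$ be a vector-valued Radon measure whose divergence is a Radon measure. If $\Sigma$ is a $C^1$ hypersurface with normal $\nu$, then $\nu\cdot Z\res\Sigma=0$.
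\end{lem}
\begin{proof}
Locally $\Sigma=\{\omega=0\}$ with $\nabla\omega\ne0$. Take $\zeta\in C_c^1(\R)$ with $\zeta'(0)=1$, test $\dv Z$ with $\tau\zeta(\omega/\tau)\varphi$, and let $\tau\downarrow0$. This gives $\int_\Sigma\varphi\nabla\omega\cdot dZ=0$.
\end{proof}

\begin{lem}\label{constancy}
Let $\lambda_j\geq0$ and $T_j$ be scalar and matrix-valued measures on $B_r'\times(-1,1)$. Suppose that $\lambda_j\wto\Theta\Hn\res\Pi$ with $\Theta$ constant, that $T_j-P_\Pi\lambda_j\to0$ in mass, and that $\dv T_j$ is bounded in mass. Then the projections of $\lambda_j\res\{|x_N|<1/2\}$ onto $\Pi$ converge to $\Theta\,dx'$ in total variation, locally in $B'_r$.
\end{lem}
\begin{proof}
Let $\chi\geq0$ be a smooth cutoff in the cylinder, and let $p_j$ be the projection of $\chi\lambda_j$. Then $p_j\wto p:=\Theta\chi(\cdot,0)$. Also $\nabla p_j=\dv Y_j+b_j$, for measures supported in a fixed compact set, with $Y_j\to0$ and $b_j$ bounded in mass. Mollify these measures at arbitrary scales $\tau_j\downarrow0$, and write
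\[
p_j=\Delta^{-1}\dv\dv Y_j+\Delta^{-1}\dv b_j .
\]
The first term tends to $0$ in distributions, and in measure by the weak $(1,1)$ estimate. The second is precompact in $L^1_{\rm loc}$, so it tends to $p$. Since $p_j\ge0$ and the integrals converge, the mollified $p_j$ tend to $p$ in $L^1$. The $\tau_j$ may be arbitrarily small, so the original $p_j$ converge in total variation. The claim follows, because $\lambda_j\wto0$ off $\Pi$.
\end{proof}

Next we show that a positive stress can replace a bound on the first variation. Projected stresses are used for Michael--Simon inequalities in \cite{DPP}, and (Fact 2) is used in a similar way in \cite{ADHR}. We say that a symmetric matrix-valued measure $A$ \emph{dominates} $m$ if $A\ge\alpha(0)Pm$ and $\dv A$ is a Radon measure.

\begin{lem}\label{positive}
\emph{(I)} Let $A$ dominate the $\Lambda$-measure $m$ in $B_{2\rho}$. Put $G:=\rho^{-1}|A|(B_{2\rho})+|\dv A|(B_{2\rho})$ and $p_\xi:=(\pi_\xi)_\#\bigl((\nu\cdot\xi)^2m\res B_\rho\bigr)$. Then, for all unit vectors $\xi$ and all $r>0$,
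\begin{equation}\label{proj}
\|p_\xi\|_{L^2}^2+m(B_\rho)+r\,\|J_r*(m\res B_\rho)\|_{L^2}^2\le C\rho^{2-n}G^2.
\end{equation}
\emph{(II)} Let $A_j$ dominate $\Lambda$-measures $m_j$ in $U$, with $|A_j|+|\dv A_j|$ locally bounded. If $m_j\wto m$ and $A_j\wto A$, then $m$ is rectifiable, $\var(m_j)\wto\var(m)$, and $\frac{dA}{dm}\nu=0$ $m$-a.e.
\end{lem}
\begin{proof}
(I) Let $\chi$ be a cutoff between $B_\rho$ and $B_{2\rho}$. The measure $A^\xi:=(\pi_\xi)_\#(\chi\,\pi_\xi A\pi_\xi)$ on $\xi^\perp$ has compact support, and its divergence has mass at most $CG$. For $z\perp\xi$ we have $Pz\cdot z\ge(\nu\cdot\xi)^2|z|^2$. Hence $A^\xi\ge\alpha(0)p_\xi I$. If $n=2$, we apply (Fact 1) to mollifications of $A^\xi$. If $n=1$, then $A^\xi$ is a function bounded by $CG$. In both cases we get the first bound.

By the area formula, $p_\xi(y)$ is the sum of $\vartheta|\nu\cdot\xi|$ over the points of $M\cap B_\rho$ above $y$. Therefore $\|p_\xi\|_{L^2}^2\ge\min\Lambda\int_{B_\rho}|\nu\cdot\xi|^3dm$. Summing over the coordinate directions gives the second bound.

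For the third, write $m\res B_\rho=\sum_im^i$ with $m^i:=\nu_i^2m\res B_\rho$. Both $r\sup_{x_i}J_r*m^i$ and $\int J_r*m^i\,dx_i$ are at most $C$ times the average of $p_{e_i}$ over the disc of radius $r$ around $\pi_{e_i}x$. So $r\|J_r*m^i\|_{L^2}^2\le C\|p_{e_i}\|_{L^2}^2$.

(II) Along a subsequence, $\var(m_j)\wto V$ and $|A_j|+|\dv A_j|\wto\omega$. By \eqref{proj},
\[
m(B_\rho(x))\le C\rho^{-n}\omega(B_{3\rho}(x))^2\quad\text{for small }\rho.
\]
For $m$-a.e.\ $x$, the ratio $\omega(B_\rho(x))/m(B_\rho(x))$ stays bounded as $\rho\downarrow0$. For $m$-a.e.\ $x$ there are also radii $\rho\downarrow0$ with $m(B_{3\rho}(x))\le3^{N+1}m(B_\rho(x))$, since otherwise $m(B_\rho(x))=o(\rho^N)$. Along these radii $m(B_\rho(x))\ge c_x\rho^n$. Thus $m$ is concentrated on a set of $\sigma$-finite $\Hn$-measure.

The first bound in \eqref{proj} passes to the limit. So, locally, the image of $(1-P\xi\cdot\xi)V$ under $\pi_\xi$ is absolutely continuous for every $\xi$. Let $E$ be purely unrectifiable with $\Hn(E)<\infty$. By (Fact 2) there is a basis of unit vectors $\xi_i$ with $\Hn(\pi_{\xi_i}E)=0$. Since $\sum_i(1-P\xi_i\cdot\xi_i)\ge c>0$, we get $m(E)=0$. This includes $\Hn$-null sets, and therefore $m$ is rectifiable.

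Lemma \ref{tangent}, applied to the rows of $A$, gives $\frac{dA}{dm}\nu=0$. As $A\ge\alpha(0)\int P\,dV$, we have $P\nu(x)=0$ for $V$-a.e.\ $(x,P)$. Hence $V=\var(m)$.
\end{proof}

The following Lemma expresses the attraction between grain boundaries.

\begin{lem}\label{virial}
Let $U''\Subset U'$ be concentric balls, and let $[u,m]$ be an $\e$-configuration in $U'$ with $\cE(U')<\infty$. There is a measure $A$ that dominates $m$ in $U''$ and satisfies
\begin{equation}\label{Abound}
|A|(U'')+|\dv A|(U'')\le C\,\cE(U'),
\end{equation}
where $C$ depends on the radii but not on $\e$. For every closed ball $B\subset U''$ and every unit vector $\xi$,
\begin{equation}\label{flat}
\int_B\bigl(1-(\nu\cdot\xi)^2\bigr)dm+\e^{-n-2}\!\int_B\!\int_Be^{-2|x-y|/\e}\bigl((x-y)\cdot\xi\bigr)^2df\,df\le C_0\,(A\xi\cdot\xi)(B),
\end{equation}
where $C_0$ depends only on $N$ and $\alpha(0)$.
\end{lem}
\begin{proof}
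Put $\|w\|_\e^2:=2\int E[w]\,dx$. Let $0\le\chi\in C_c^\infty(U')$ equal $1$ on $U''$, and let $F:=\chi f$. On $\R^N$ we have $L_\e(\chi u)=F-\tilde g$, where
\[
\tilde g:=\chi g+2\e\nabla\chi\cdot\nabla u+\e u\Delta\chi,\qquad\e^{-1}\|\tilde g\|_{L^2}^2\le C\cE(U').
\]
So $\chi u=\tilde u-w$, with $\tilde u:=K_\e*F$ and $w:=K_\e*\tilde g$. By Plancherel's theorem, $\|w\|_\e^2\le\e\|\tilde g\|_{L^2}^2$ and $\|\nabla w\|_\e^2\le\e^{-1}\|\tilde g\|_{L^2}^2$. In particular $\|\tilde u\|_\e^2\le C\cE(U')$.

Let the subscript $\tau$ denote convolution with $J_\tau$. Then
\[
\dv\bigl(S[(\chi u)_\tau]-S[\tilde u_\tau]\bigr)=-F_\tau\nabla w_\tau-\tilde g_\tau\nabla(\chi u)_\tau .
\]
The last term has $L^1$-norm at most $C\cE(U')$. For the other one we use that $F_\tau=L_\e\tilde u_\tau$ is \emph{nonnegative}:
\[
\int|F_\tau\nabla w_\tau|\,dx=\int(L_\e\tilde u_\tau)\,|\nabla w_\tau|\,dx\le\|\tilde u\|_\e\|\nabla w\|_\e\le C\cE(U').
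\]
Hence $\dv(S[\chi u]-S[\tilde u])$ is a measure of mass at most $C\cE(U')$.

By \eqref{rods2}, $R_\tau:=R[K_\e,F_\tau]\ge0$ has the same divergence as $S[\tilde u_\tau]$. Since $\tilde u_\tau$ decays exponentially, we may test this identity with $X(x)=x$. We find that $\operatorname{tr}R_\tau$ has mass $\int\operatorname{tr}S[\tilde u_\tau]\,dx\le C\cE(U')$. Let $R\geq0$ be a weak-$*$ limit point of $R_\tau$, and put $A:=\alpha(\eta)Pm+R$. In $U''$ we have $\dv A=h-\dv(S[\chi u]-S[\tilde u])$, which proves \eqref{Abound}.

Finally, $|K_\e'(r)|/r\ge c\,\e^{-n-2}e^{-2r/\e}$, and a ball contains the segment between any two of its points. We apply \eqref{rods} on a ball slightly larger than $B$, let $\tau\downarrow0$, and shrink that ball to $B$. This bounds the double integral in \eqref{flat} by $C_0(R\xi\cdot\xi)(B)$. The first integral is $\int_BP\xi\cdot\xi\,dm$.
\end{proof}

We now prove compactness at a fixed width. The use of the constancy lemma to preserve the multiplicities follows \cite{All,DR}.

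\begin{lem}\label{compact}
Let $\e=1$ and $0\le\kappa_j\to0$. Let $u_j\geq0$ be bounded in $H^1_{\rm loc}(U)$, let $m_j$ be $\Lambda$-measures, and define $\beta_j$, $f_j$ by \eqref{moll} with $\kappa=\kappa_j$. Assume that, on every ball compactly contained in $U$:
\begin{itemize}
\item[(i)] $L_1u_j-J_{\kappa_j}*f_j$ is bounded in $L^2$;
\item[(ii)] $T_j:=S[u_j]dx+\beta_jP_jm_j+Y_j$ has divergence of bounded mass, for some matrix-valued measures $Y_j$ that tend to $0$ in mass;
\item[(iii)] $m_j$ is dominated by measures $A_j$ with $|A_j|+|\dv A_j|$ of bounded mass.
\end{itemize}
Then, along a subsequence, $u_j\to u$ strongly in $H^1_{\rm loc}(U)$, and there is a $\Lambda$-measure $m$ such that
\begin{equation}\label{product}
\Phi(J_{\kappa_j}*u_j)\var(m_j)\wto\Phi(u)\var(m)\quad\text{for every Lipschitz }\Phi:\R\to\R.
\end{equation}
\end{lem}

By Lemma \ref{virial}, the hypotheses hold with $\kappa_j=0$ and $Y_j=0$ for $1$-configurations with $\cE_j$ locally bounded.

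\begin{proof}
By Lemma \ref{positive}, we may assume that $\var(m_j)\wto\var(m)$ with $m=\vartheta\Hn\res M$ rectifiable. Every finite measure $\lambda$ satisfies
\[
\|\lambda\|_{H^{-3/4}}^2\le C\int_0^1r^{1/2}\|J_r*\lambda\|_{L^2}^2\,dr,
\]
because $\widehat J\ge\widehat J(0)/2$ near the origin. So \eqref{proj} shows that $m_j$ and $f_j\le Cm_j$ are bounded in $H^{-3/4}_{\rm loc}$. By (i), $u_j$ is bounded in $H^{5/4}_{\rm loc}$, and a subsequence converges strongly in $H^1_{\rm loc}$. For a cutoff $\chi\ge0$,
\[
\int\chi\,|J_{\kappa_j}*u_j-J_r*u|\,dm_j\le C\|\chi\,(J_{\kappa_j}*u_j-J_r*u)\|_{H^1}.
\]
The right side vanishes as $j\to\infty$ and then $r\downarrow0$. Likewise $\int\chi|u-J_r*u|\,dm\to0$. Since $J_r*u$ is continuous, \eqref{product} follows.

It remains to show that $\vartheta\in\Lambda$. Let $\omega$ be a weak-$*$ limit of $|\dv T_j|$. For $m$-a.e.\ $x_0$, the measure $m$ has an approximate tangent plane with multiplicity $\vartheta(x_0)$, and $x_0$ is a Lebesgue point of $u$ and $P$ with respect to $m$. Moreover, $\omega(B_\rho(x_0))=O(\rho^n)$ and $\int_{B_\rho(x_0)}E[u]\,dx=o(\rho^n)$. We may suppose that $x_0=0$ and that the tangent plane is $\Pi$. Put $\beta_*:=\alpha(1-u(0))$ and $\lambda_j:=\beta_*|\nu_N|m_j$. By \eqref{product} and the strong convergence of $u_j$,
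\[
\lim_{\rho\downarrow0}\limsup_{j\to\infty}\rho^{-n}|T_j-P_\Pi\lambda_j|(B_{2\rho})=0.
\]
Hence Lemma \ref{constancy} applies to a diagonal sequence of blow-ups, with $\Theta=\beta_*\vartheta(0)$. By the area formula, the projections in that Lemma have densities in the closed set $\beta_*(\Lambda\cup\{0\})$. So $\vartheta(0)\in\Lambda$.
\end{proof}

For $a\in\Lambda$, the \emph{wall} of misorientation $a$ is the $1$-configuration
\[
m=a\,\Hn\res\Pi,\qquad u=(1-d(a))\,e^{-|x_N|}.
\]
It has zero residuals and $T=P_\Pi\mu$. Its energy per unit area of $\Pi$ is $\sigma(a)$.

\begin{lem}\label{wall}
Let $[u,m]$ be a $1$-configuration in $\R^N$ with zero residuals, such that $x_N=y_N$ for $f\otimes f$-a.e.\ $(x,y)$. Then $[u,m]$ is either $[0,0]$ or a translate of a wall.
\end{lem}
\begin{proof}
After a translation, $f$ is concentrated on $\Pi$. Outside $\Pi$ we have $-\Delta\eta+\eta=1$ and $\eta\ge0$, so $\eta>0$ and $\alpha'(\eta)>0$ there. Thus $m=\vartheta\Hn\res\Pi$ with $\vartheta\in\Lambda\cup\{0\}$. By Lemmas \ref{virial} and \ref{positive}, $\vartheta\in L^2_{\rm loc}(\Pi)$.

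For a cutoff $\chi$, the function $u-K*(\chi f)$ is smooth in the interior of $\{\chi=1\}$. The trace of $K*(\chi f)$ on $\Pi$ is $\frac12(1-\Delta')^{-1/2}(\chi\alpha'(\eta)\vartheta)$. So the trace of $u$ belongs to $H^1_{\rm loc}(\Pi)$.

Let $X\in C_c^\infty(\R^N)^N$ with $X_N=0$. We mollify the equation $L_1u=f$ in $x'$, test it with the derivative of the mollified solution along $X$, and pass to the limit. This gives $\int S[u]:\nabla X\,dx=-\int_\Pi\alpha'(\eta)\vartheta\,X\cdot\nabla'u\,dx'$. Therefore $\dv T=0$ implies
\[
\int_\Pi\vartheta\,\dv'\bigl(\alpha(\eta)X\bigr)\,dx'=0.
\]
By approximation this holds for compactly supported $X\in H^1(\Pi)^n\cap L^\infty(\Pi)^n$. Taking $X=Y/\alpha(\eta)$ with $Y$ smooth, we see that $\vartheta$ is a constant $a$.

The difference $w:=u-(1-d(a))e^{-|x_N|}$ is bounded. We test its equation with $\psi^2w$. Since $\alpha'$ is nondecreasing, we obtain $\int\psi^2w^2dx\le\int|\nabla\psi|^2w^2dx$. Letting $\psi$ tend to $e^{-|x|/2}$ gives $w=0$. If $a=0$, then $d(a)=1$ and $u=0$.
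\end{proof}

The last Lemma collects the arguments in the time variable, which are of the kind used in \cite{MR}. Let $D_j\ge0$ be bounded in $L^1(0,\infty)$. In the applications $D_j(t)=\cD^j_t(\T)$. We say that a convergence holds \emph{on bounded slices} if, for a.e.\ $t$, it holds along every subsequence on which $D_j(t)$ is bounded. By Fatou's lemma, such subsequences exist for a.e.\ $t$.

\begin{lem}\label{time}
\emph{(I)} If real functions $F_j$ are locally equi-integrable on $[0,\infty)$ and $F_j(t)\to F(t)$ on bounded slices, then $F_j\to F$ in $L^1_{\rm loc}([0,\infty))$.

\emph{(II)} Let $V_t^j$ be varifolds on $\T$ of uniformly bounded mass, with $V^j_t\wto\var(\lambda_t)$ on bounded slices. Let $w^j(t,x,P)$ satisfy $Pw^j=0$ and $\int|w^j|^2dV_t^j\le D_j(t)$. Then there are a subsequence and $w\in L^2(\lambda_tdt)^N$ with $Pw=0$ such that
\[
\iint w^j\cdot X\,dV^j_tdt\to\iint w\cdot X\,d\lambda_tdt,\qquad
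\iint\varphi|w|^2d\lambda_tdt\le\liminf_{j\to\infty}\iint\varphi|w^j|^2dV_t^jdt
\]
on every bounded time interval, for all continuous $X$ and $\varphi\ge0$.

\emph{(III)} Let $\theta\in BV_{\rm loc}(Q;\cO)$ with $|D_{t,x}\theta|\ll\lambda_tdt$. Suppose that, for some $Z_0\in L^1_{\rm loc}(Q)^{N+1}$, the space-time divergence of $(1,w)\lambda_tdt+Z_0\,dx\,dt$ is a nonpositive distribution. Then $\partial_t\theta+w\cdot D\theta=0$.
\end{lem}
\begin{proof}
(I) For each $L$, $|F_j-F|\mathbf 1_{\{D_j\le L\}}\to0$ a.e., and $|\{D_j>L\}|\le C/L$. So $F$ is measurable, $F_j\to F$ locally in measure, and Vitali's theorem applies.

(II) By (I), $V_t^jdt\wto\var(\lambda_t)dt$. We apply (Fact 3) in the variables $(t,x,P)$. The relation $Pw^j=0$ passes to the limit. No mass concentrates at the ends of a time interval, since $\int|w^j|dV_t^j$ is bounded in $L^2(dt)$.

(III) The measure $D_{t,x}\theta$ is concentrated on countably many $C^1$ hypersurfaces, and it is normal to them. A nonpositive distribution is a Radon measure. By Lemma \ref{tangent}, $(1,w)$ is tangent to these hypersurfaces $\lambda_tdt$-a.e., and hence $|D_{t,x}\theta|$-a.e.
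\end{proof}

\begin{rem}\label{helly}
We shall use two standard compactness statements three times. First, suppose that \eqref{lei} holds with uniformly bounded masses. Suppose also that $h^j_t(\nabla\varphi)$, and $r_t^j(\varphi)$ if present, are bounded in $L^1_{\rm loc}(dt)$. Then $t\mapsto\mu_t^j(\varphi)$ has locally uniformly bounded variation for $0\le\varphi\in C^1(\T)$. By Helly's theorem, a subsequence of $\mu^j_t$ converges for every $t\ge0$. Second, \eqref{thetat} gives $\|\theta(t)-\theta(s)\|_{L^1}\le C|t-s|^{1/2}$. Together with $|D\theta(t)|\le m_t$, this gives compactness in $C_{\rm loc}([0,\infty);L^1(\T))$ and a bound in $BV_{\rm loc}(Q)$.
\end{rem}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\noindent\textbf{Proof of Theorem \ref{T1}.}
We approximate each set $\{\theta\ge\gamma_i\}$, $1\le i\le q$, by an Allen--Cahn field $z_i$. For $0<\delta<1$, let $m^\delta:=\sum_ic_i\bigl(\frac\delta2|\nabla z_i|^2+\frac1\delta W(z_i)\bigr)dx$. With the notation \eqref{moll} for $m=m^\delta$, we solve
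\begin{equation}\label{AC}
\partial_tu-\Delta u+u=J_\kappa*f,\qquad\delta\beta\,\partial_tz_i=\delta\dv(\beta\nabla z_i)-\frac\beta\delta W'(z_i).
\end{equation}
We take $u(0)=u_0$. For $z_i(0)\in H^1(\T;[0,1])$ we take Modica--Mortola recovery sequences \cite{Mod} for the sets $\{\theta_0\ge\gamma_i\}$, rearranged pointwise so that $z_1(0)\ge\dots\ge z_q(0)$. The rearrangement preserves the limits and the sum of the $q$ energies. By lower semicontinuity, each energy measure still converges to the corresponding perimeter measure. So $m_0^\delta\wto|D\theta_0|$.

After division by $\delta\beta$, the second equation in \eqref{AC} is a semilinear heat equation, like the first. The nonlinearities are locally Lipschitz from $H^1$ to $L^2$, so there is a local strong solution. The drift $\nabla\log\beta$ is H\"older continuous, so $z_i(t)\in C^2(\T)$ for $t>0$. The comparison principle gives $u\ge0$ and $1\ge z_1\ge\dots\ge z_q\ge0$. Differentiating $\mu_t(\varphi)$, and using $(\partial_t\beta)m^\delta=-(J_\kappa*\partial_tu)f$, we obtain \eqref{lei} as an equality, with the additional term $r_\tau(\varphi)$ and with
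\[
h=-\partial_tu\nabla u-\delta\beta\sum c_i\partial_tz_i\nabla z_i,\qquad\cD=(\partial_tu)^2+\delta\beta\sum c_i(\partial_tz_i)^2 .
\]
The choice $\varphi=1$ bounds the energy and the total dissipation uniformly in $\delta$. In particular the solution is global. The second equation in \eqref{AC} also gives
\begin{equation}\label{ACstress}
\dv\Bigl(\beta\Bigl(m^\delta I-\delta\sum c_i\nabla z_i\otimes\nabla z_i\Bigr)\Bigr)=-\delta\beta\sum c_i\partial_tz_i\nabla z_i-f\,\nabla(J_\kappa*u).
\end{equation}
The function $\theta^\delta:=\gamma_0+\sum c_i\int_0^{z_i}\sqrt{2W}$ satisfies $|\nabla\theta^\delta|\le m^\delta$ and $|\partial_t\theta^\delta|^2\le2m^\delta\,\delta\sum c_i(\partial_tz_i)^2$, as densities. Hence it satisfies \eqref{thetat}.

Now let $\delta\downarrow0$. By the Aubin--Lions lemma and Remark \ref{helly}, along a subsequence $u^\delta\to u$ in $C_{\rm loc}([0,\infty);L^2)$, $\partial_tu^\delta\to\partial_tu$ weakly in $L^2(Q)$, $\theta^\delta\to\theta$ in $C_{\rm loc}([0,\infty);L^1)$, and $\mu_t^\delta\wto\mu_t$ for all $t$. The limit $\theta$ is $\cO$-valued, because the $z_i$ are ordered and $\int W(z_i)\,dx\to0$. Also $\beta^\delta(t)\to\beta(t)$ in $C^1(\T)$.

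Fix $t$ and a subsequence on which $\cD_t^\delta(\T)$ is bounded. Then $u^\delta(t)$ is bounded in $H^2$, so it converges to $u(t)$ in $H^1$. Since
\[
\delta\Delta z_i-\delta^{-1}W'(z_i)=\delta\partial_tz_i-\delta\nabla\log\beta\cdot\nabla z_i,
\]
(Fact 4) applies to each $z_i$. So every limit point $m_t$ of $m_t^\delta$ is a $\Lambda$-measure, and $m_t\geq|D\theta(t)|$. It is determined by $\mu_t=E[u(t)]dx+\beta m_t$, and hence does not depend on the subsequence. Consequently, on bounded slices,
\[
V_t^\delta:=\delta\beta^\delta\sum c_i\var[z_i]\wto\var(\beta m_t),
\]
and the tensor in \eqref{ACstress} converges to $\beta Pm_t$.

We give the $i$-th summand of $V^\delta_t$ the normal velocity $-\partial_tz_i\nabla z_i/|\nabla z_i|^2$, and we take the weighted average where summands overlap. Lemma \ref{time}\,(II) yields the limit velocity $v$. By Lemma \ref{time}\,(I), $u^\delta\to u$ in $L^2_{\rm loc}([0,\infty);H^1)$, $m_t^\delta dt\wto m_tdt$, and $J_\kappa*(\varphi f^\delta)\to J_\kappa*(\varphi f)$ in $L^2_{\rm loc}(\overline Q)$ for continuous $\varphi$. With these convergences we pass to the limit in the first equation of \eqref{AC}, in \eqref{ACstress} and in \eqref{thetat}. In the energy identity we use lower semicontinuity for the dissipation. \qed
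\bigskip

\noindent\textbf{Proof of Theorem \ref{T2}.}
We begin with two properties of an $\e$-configuration. First, the dilation $x\mapsto(x-x_0)/\rho$ turns it into an $\e/\rho$-configuration. The images of $m$, $f$, $\mu$ and $T$ are multiplied by $\rho^{-n}$, that of $h$ by $\rho^{1-n}$, and that of $\e^{-1}g^2dx$ by $\rho^{2-n}$.

Second, let $\psi>0$ satisfy $\e|\nabla\psi|\le\psi$, and let $\chi\ge0$ be Lipschitz with compact support. We test the first equation in \eqref{config} with $\psi\chi u$. Using $u\le1$, $u|\nabla u|\le E[u]$ and $|ug|\le\frac12E[u]+\e g^2$, we get
\begin{equation}\label{cacc}
\int\psi\chi\,d\mu\le C\int\psi\chi\,(dm+\e g^2dx)+C\e\int\psi|\nabla\chi|E[u]\,dx.
\end{equation}

\medskip\noindent\emph{Step 1: reduction to a plane.}
The assertions are local. By Lemmas \ref{virial} and \ref{positive}, $m$ is rectifiable, and along a subsequence the measures $A_j$ of Lemma \ref{virial} converge to some $A$ with $\frac{dA}{dm}\nu=0$. We may assume that $\cE_j$, $T_j$ and $\bigl|\e_j|\nabla u_j|^2-E[u_j]\bigr|dx$ converge to measures $\cE$, $T$ and $\Xi$. By \eqref{cacc} with $\psi=1$, we have $\alpha(0)m\le\mu\le Cm$. Hence $\mu$ is rectifiable and $|T|+\Xi\le Cm$.

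For $m$-a.e.\ $x_0$, the blow-ups of $m$, $\mu$, $T$ and $\Xi$ at $x_0$ are constant multiples $\vartheta$, $\Theta$, $T_0$ and $\Xi_0$ of the area measure of the tangent plane. We may take this plane to be $\Pi$. Moreover, $\cE(B_\rho(x_0))=O(\rho^n)$ and $(Ae_N\cdot e_N)(B_\rho(x_0))=o(\rho^n)$. We must prove that $T_0=\Theta P_\Pi$, that $\Xi_0=0$, and that $\Theta$ and $\vartheta$ are as stated.

We replace our sequence by a diagonal sequence of dilations around $x_0$. Then the domains exhaust $\R^N$, we still have $\e_j\to0$, $\cE_j$ is locally bounded, and the four measures converge to their blow-ups. On the cylinder $Z:=B_2'\times(-2,2)$ we define the \emph{defect}
\begin{align*}
\varrho_j:={}&|h_j|+\e_j^{-1}g_j^2\,dx+\mu_j\res\{|x_N|>1/2\}+(1-\nu_N^2)\,m_j\\
&+\Bigl(\e_j^{-n-2}\int_Ze^{-2|x-y|/\e_j}(x_N-y_N)^2df_j(y)\Bigr)f_j .
\end{align*}
The last term scales like $\mu_j$. By the scaling rules and \eqref{flat}, we can choose the diagonal sequence so that $\varrho_j(Z)\to0$.

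Put $X_j:=|T_j-P_\Pi\mu_j|$. The trace of $T_j-P_\Pi\mu_j$ is $(E[u_j]-\e_j|\nabla u_j|^2)dx$. So both $T_0=\Theta P_\Pi$ and $\Xi_0=0$ follow if $X_j$ tends to $0$ near the origin.

\medskip\noindent\emph{Step 2: averages over columns.}
For a measure $\lambda$ on $Z$ and $s\in\{\frac12,1\}$, let
\[
\av\lambda_s(x'):=C_s\,\e_j^{-n}\int_Ze^{-s|x'-y'|/\e_j}\,d\lambda(y),\qquad C_s^{-1}:=\int_{\R^n}e^{-s|y'|}dy' .
\]
Then $\int\av\lambda_s\,dx'=\lambda(Z)$. We use \eqref{cacc} with $\psi(y)=e^{-|x'-y'|/\e_j}$ and a cutoff in $Z$ that equals $1$ on $B'_{3/2}\times(-1,1)$. This gives
\[
\av{\mu_j}_1\le C\av{\nu_N^2m_j}_1+C\av{\varrho_j}_1+C\e_j\av{\mu_j}_1+o(1)\quad\text{on }B_1'.
\]
The first term on the right is bounded in $L^2$, by \eqref{proj} and \eqref{Abound}. The others tend to $0$ in $L^1$. Hence $\av{\mu_j}_1$ is equi-integrable on $B_1'$, and so are $\av{m_j}_1$ and $\av{X_j}_1$.

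\medskip\noindent\emph{Step 3: a column with small defect consists of walls.}
Let
\[
\mathcal S:=\Bigl\{\Bigl(\sum_{i=1}^I\sigma(a_i),\ \sum_{i=1}^Ia_i,\ 0\Bigr):\ I\ge0,\ a_i\in\Lambda\Bigr\},\qquad\mathbf p_j:=\bigl(\av{\mu_j}_1,\av{m_j}_1,\av{X_j}_1\bigr).
\]
Let $x_j'\in B_1'$ be points where $\av{\mu_j}_{1/2}$ is bounded and $\av{\varrho_j}_{1/2}$ tends to $0$. We claim that a subsequence of $\mathbf p_j(x_j')$ converges to a point of $\mathcal S$.

We dilate by $1/\e_j$ around $(x_j',0)$ and keep the notation. This gives $1$-configurations on cylinders that contain $\{|y'|<1/\e_j,\ |y_N|<2/\e_j\}$. On these cylinders,
\begin{equation}\label{column}
\int e^{-|y'|/2}d\cE_j\le C,\qquad\int e^{-|y'|/2}d\varrho_j\to0 .
\end{equation}
Given heights $|t_j|\le1/\e_j$, we translate the configurations by $-t_je_N$. By Lemma \ref{compact} and \eqref{column}, a subsequence converges to a $1$-configuration in $\R^N$ with zero residuals. The last term of the defect shows that $x_N=y_N$ for $f\otimes f$-a.e.\ $(x,y)$. By Lemma \ref{wall}, the limit is zero or a translate of a wall.

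Each wall contributes at least a fixed positive amount to the first integral in \eqref{column}. We can therefore choose a subsequence, and heights $t_j^1,\dots,t_j^I$ with diverging mutual distances, such that the $i$-th translates converge to a wall of misorientation $a_i$, and such that $I\ge0$ is maximal among all these choices. The third term of the defect gives $|t^i_j|\le1/(2\e_j)+1$ for large $j$. Let
\[
\mathcal R_{j,L}:=\{t:\ |t|\le1/\e_j\ \text{ and }\ |t-t_j^i|\ge L\text{ for all }i\}.
\]
In the rest of this step, $o(1)$ denotes a quantity that vanishes as $j\to\infty$ and then $L\to\infty$.

For every fixed $\rho>1$,
\begin{equation}\label{small}
\sup_{t\in\mathcal R_{j,L}}\cE_j(B_{3\rho}(te_N))=o(1).
\end{equation}
Indeed, let $t_j\in\mathcal R_{j,L}$ and pass to a subsequence. If $t_j$ stays at bounded distance from some $t_j^i$, the limit is at most $C_\rho e^{-2L}$. Otherwise it is $0$, by the maximality of $I$.

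By \eqref{proj} and \eqref{Abound},
\[
m_j(B_\rho(te_N))\le C_\rho\,\cE_j(B_{3\rho}(te_N))^2.
\]
We sum this over a maximal $1$-separated subset of $\mathcal R_{j,L}$. We estimate one factor by \eqref{small} and the sum of the others by \eqref{column}. Thus $m_j(B'_{\rho-1}\times\mathcal R_{j,L})=o(1)$. By \eqref{column} we also have
\begin{equation}\label{tail}
\int_{\{|y'|\ge\rho-1\}}e^{-|y'|}d\mu_j\le Ce^{-\rho/2}.
\end{equation}
Since $\rho$ is arbitrary, $\int_{\{y_N\in\mathcal R_{j,L}\}}e^{-|y'|}dm_j=o(1)$.

We now apply \eqref{cacc} with $\psi=e^{-|y'|}$. For $\chi$ we take $\min\{1,\dist(y_N,\R\setminus\mathcal R_{j,L})\}$, multiplied by a horizontal cutoff at $|y'|=1/(2\e_j)$. The gradient of $\chi$ is supported in the slabs $L\le|y_N-t_j^i|\le L+1$, in $\{|y_N|\ge1/\e_j-1\}$, and in $\{|y'|\ge1/(2\e_j)\}$. These regions contribute $o(1)$, by the decay of the walls, the smallness of the defect, and \eqref{tail}. It follows that the integral of $e^{-|y'|}d\mu_j$ outside the slabs $\{|y_N-t_j^i|<L+1\}$ is $o(1)$.

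Inside the $i$-th slab we use Lemma \ref{compact} and \eqref{tail}. Its contribution to $\mathbf p_j(x'_j)$ is $(\sigma(a_i),a_i,0)+o(1)$. For the third component, note that $u_j$ converges strongly in $H^1_{\rm loc}$, that a wall has $S[u]=E[u]P_\Pi$, and that the tilt of $m_j$ is part of the defect. The claim is proved.

\medskip\noindent\emph{Step 4: conclusion.}
We return to the scale of Step 2. The set where $\av{\mu_j}_{1/2}>L$ or $\av{\varrho_j}_{1/2}>\varrho_j(Z)^{1/2}$ has measure at most $C/L+\varrho_j(Z)^{1/2}$. On the rest of $B_1'$, Step 3 shows that $\dist(\mathbf p_j,\mathcal S)\to0$ uniformly. Hence $\dist(\mathbf p_j,\mathcal S)\to0$ in measure on $B_1'$.

By equi-integrability, $\av{X_j}_1\to0$ in $L^1(B_1')$. So $X_j(B'_{3/4}\times(-2,2))\to0$, as required in Step 1. Lemma \ref{constancy} now gives $\av{\mu_j}_1\to\Theta$ in $L^1(B'_{1/2})$. Only finitely many points of $\mathcal S$ have first coordinate below a given bound. Therefore some point of $\mathcal S$ has first coordinate $\Theta$. Let $(\Theta,s^*,0)$ be the one with the largest second coordinate. Then $(\av{m_j}_1-s^*)^+\to0$ in measure on $B'_{1/2}$, and hence in $L^1$. Since $\av{m_j}_1\wto\vartheta$, we conclude that $\vartheta\le s^*$. \qed

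\section{Proof of Main Theorems \ref{M1} and \ref{M2}}

\subsection{Proof of Main Theorem \ref{M1}}

Let $\e=1$, and take the solutions of Theorem \ref{T1} as $\kappa\downarrow0$. We often omit the index $\kappa$. Since $J_\kappa*u_0\to u_0$ $\Hn$-a.e., the initial energy measures converge to $E[u_0]dx+\alpha(\eta_0)|D\theta_0|$. So the energies are uniformly bounded, and $D_\kappa(t):=\cD^\kappa_t(\T)$ is bounded in $L^1(0,\infty)$.

We first estimate the commutators. Let $F:=J_\kappa*f=\partial_tu+L_1u$. Since $J_\kappa\le C\,J_{4\kappa}*J_\kappa$ and $f\ge0$, we have $0\le F\le C\,J_{4\kappa}*F$. Hence
\begin{equation}\label{Fbound}
\|F\|_{H^{-1}}\le C(1+D_\kappa^{1/2}),\qquad\kappa\|F\|_{L^2}\le C(1+\kappa D_\kappa^{1/2}).
\end{equation}
Moreover, $|\varphi F-J_\kappa*(\varphi f)|\le\kappa\|\nabla\varphi\|_\infty F$. It follows that
\begin{equation}\label{rbound}
|r_t(\varphi)|\le C_\varphi D_\kappa^{1/2}\,\kappa\|F\|_{L^2}\le C_\varphi(D_\kappa^{1/2}+\kappa D_\kappa),
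\end{equation}
which is locally equi-integrable in $t$. For the same reason, there is a matrix-valued measure $Y$, of mass at most $C\kappa\|F\|_{L^2}$, such that
\[
\int\nabla X:dY=\int\nabla u\cdot\bigl(XF-J_\kappa*(Xf)\bigr)dx\quad\text{for all }X\in C^1(\T)^N.
\]
By \eqref{AP},
\begin{equation}\label{total}
\dv\bigl(S[u]dx+\beta Pm+Y\bigr)=\beta v\,m-\partial_tu\nabla u\,dx=h_t .
\end{equation}

By the Aubin--Lions lemma and Remark \ref{helly}, along a subsequence $u^\kappa$, $\partial_tu^\kappa$, $\theta^\kappa$ and $\mu_t^\kappa$ converge in the same senses as in the proof of Theorem \ref{T1}.

Fix $t$ and a subsequence on which $D_\kappa(t)$ is bounded. We verify the hypotheses of Lemma \ref{compact}. Condition (i) is clear. The kernel $k:=J_\kappa*K*J_\kappa$ is radially nonincreasing, as a convolution of such functions. We have $J_\kappa*u=k*f-J_\kappa*w$, where $w:=K*\partial_tu$ is bounded in $H^2(\T)$. By \eqref{rods2} and \eqref{AP}, the measure $A:=\beta Pm+R[k,f]$ satisfies
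\[
\dv A=\beta v\,m+f\,\nabla(J_\kappa*w),\qquad\int|\nabla(J_\kappa*w)|\,df\le\int|\nabla w|F\,dx\le C\|w\|_{H^2}\|F\|_{H^{-1}}.
\]
The mass of $\operatorname{tr}R[k,f]$ on $\T$ is $-\frac12\int_\T\bigl((z\cdot\nabla k)*f\bigr)df$. We distribute the factor $z$ over the three factors of $J_\kappa*\nabla K*J_\kappa$. We have $|z|J_\kappa\le\kappa J_\kappa$, and the Fourier transform of $z\cdot\nabla K$ at frequency $p$ is $O((1+|p|^2)^{-1})$. So this mass is at most $C\|F\|_{H^{-1}}^2+C\kappa\|F\|_{L^2}\|F\|_{H^{-1}}$, which is bounded by \eqref{Fbound}. This proves (iii). Now \eqref{proj} gives $\|F\|_{L^2}\le C\kappa^{-1/2}$. Therefore $Y\to0$ in mass and $r_t(\varphi)\to0$, and (ii) follows from \eqref{total}.

By Lemma \ref{compact}, on bounded slices $u^\kappa(t)\to u(t)$ in $H^1$, and \eqref{product} holds with a $\Lambda$-measure $m_t\ge|D\theta(t)|$. This measure does not depend on the subsequence, because $\mu_t=E[u(t)]dx+\alpha(\eta(t))m_t$. Lemma \ref{time}\,(II), applied to $\var(\beta^\kappa m_t^\kappa)$ and $v^\kappa$, gives a normal velocity $v$. With Lemma \ref{time}\,(I), \eqref{Fbound} and \eqref{rbound}, we pass to the limit in the first equation of \eqref{AP}, in \eqref{total}, in \eqref{thetat}, and in the energy inequality.

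We test the limit equation $\partial_tu+L_1u=\alpha'(1-u)m_t$ with $(u-1)^+$. Since $\alpha'=0$ on $(-\infty,0]$, we get $u\le1$. Thus (S0), (S1) and (S3) hold. Finally, \eqref{thetat} and $|D\theta(t)|\le m_t$ give $|D_{t,x}\theta|\ll m_tdt$. By (S3), the measure $(\mu_t,h_t)dt$ has nonpositive space-time divergence. So Lemma \ref{time}\,(III) applies with $\lambda_t=\alpha(\eta)m_t$ and $Z_0=(E[u],-\partial_tu\nabla u)$, and it gives (S2). \qed

\subsection{Proof of Main Theorem \ref{M2}}

By (S3) with $\varphi=1$, the energies are uniformly bounded, and $D_j(t):=\cD_t^j(\T)$ is bounded in $L^1(0,\infty)$. The residuals satisfy
\[
\e_j^{-1}\|g^j\|^2_{L^2}\le D_j(t),\qquad|h_t^j|(\T)\le\bigl(2\mu_t^j(\T)D_j(t)\bigr)^{1/2}.
\]
By (S2), \eqref{thetat} holds with a uniform constant. Remark \ref{helly} now gives the convergence of $\mu_t^j$ and $\theta^j$.

Fix $t$ and a subsequence on which $D_j(t)$ is bounded. Along a further subsequence, $m^j_t\wto m\ge|D\theta(t)|$, and Theorem \ref{T2} applies. This proves (B2), where the last assertion uses that $\sigma$ is increasing and subadditive. It also shows that, on bounded slices, $T_t^j\wto P\mu_t$ and $\e_j|\nabla u^j|^2-E[u^j]\to0$ in $L^1(\T)$. Hence (B1) follows from Lemma \ref{time}\,(I).

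Consider the varifolds
\[
V_t^j:=\e_j\var[u^j(t)]+\var\bigl(\alpha(\eta^j)m_t^j\bigr).
\]
The two summands are mutually singular. Put $w^j:=-\partial_tu^j\nabla u^j/|\nabla u^j|^2$ on the first and $w^j:=v^j$ on the second. Then $Pw^j=0$. The spatial marginal of $w^jV_t^j$ is $h_t^j$, and that of $|w^j|^2V_t^j$ is at most $\cD_t^j$. The spatial marginals of $V_t^j$ and $PV_t^j$ are
\[
\mu_t^j+\bigl(\e_j|\nabla u^j|^2-E[u^j]\bigr)dx\qquad\text{and}\qquad T_t^j+\bigl(\e_j|\nabla u^j|^2-E[u^j]\bigr)I\,dx.
\]
On bounded slices they converge to $\mu_t$ and $P\mu_t$. Every limit varifold $V$ therefore satisfies $\int|P\nu(x)|^2dV=0$, which means that $V=\var(\mu_t)$.

Lemma \ref{time}\,(II) yields a normal field $H$ with $h_t^jdt\wto H\mu_tdt$, together with the lower bound for the dissipation. Passing to the limit in $\dv T_t^j=h_t^j$ and in \eqref{lei}, we obtain (B3). Since $\alpha(0)m^j_t\le\mu_t^j$, the limit of \eqref{thetat} and (B2) give $|D_{t,x}\theta|\ll\mu_tdt$. So (B4) follows from (B3) and Lemma \ref{time}\,(III). \qed
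\bigskip

\noindent\textbf{Proof of the Corollary.}
Given $\iota>0$, choose finitely many disjoint compact sets $\Sigma_l$ that cover the jump set of $\theta_0$ up to $\Hn$-measure $\iota$. We can arrange that each lies in a $C^1$ hypersurface and that $[\theta_0]$ is a constant $a_l>0$ on it. Put
\[
u_0^\e:=\max_l\,(1-d(a_l))\,e^{-\dist(\cdot,\Sigma_l)/\e}.
\]
Then $\eta_0^\e\le d(a_l)$ on $\Sigma_l$, and $E[u_0^\e]\le\sum_l(1-d(a_l))^2\e^{-1}e^{-2\dist(\cdot,\Sigma_l)/\e}$. The Minkowski content of a compact subset of $\Sigma_l$ equals its $\Hn$-measure \cite[Theorem 2.106]{AFP}, so $\e^{-1}e^{-2\dist(\cdot,\Sigma_l)/\e}dx\wto\Hn\res\Sigma_l$. Letting $\iota$ tend to $0$ slowly with $\e$, we obtain data of bounded energy with $\mu_0\le\sigma([\theta_0])\Hn$.

We apply Main Theorems \ref{M1} and \ref{M2} to these data. Since $\sigma(|a-b|)$ is a metric on $\cO$, the partition energy is lower semicontinuous in $L^1$ \cite{AB}. Let $0\le\varphi\in C^1(\T)$, and let $t\downarrow0$ through times at which (B2) holds. Then, by (B3),
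\[
\int\varphi\,\sigma([\theta_0])\,d\Hn\le\liminf\int\varphi\,\sigma([\theta(t)])\,d\Hn\le\limsup\mu_t(\varphi)\le\mu_0(\varphi).
\]
Hence $\mu_0=\sigma([\theta_0])\Hn$. \qed

\section{Steady states with Dirichlet data}

In this section we prove Main Theorem \ref{M3}. Let $[\eta,\theta]$ be a local minimizer, and let $\lambda:=|D\theta|+|\theta-\gamma|\Hn\res\Gamma$. The functional is convex in each variable. So each component is a global minimizer when the other is fixed, which is the steady-state condition of \cite{MSW}. Truncating $\eta$ to $[0,1]$ does not increase the energy, so this constraint can be ignored. Therefore
\begin{equation}\label{EL}
\int_\Omega\Bigl(\e\nabla u\cdot\nabla w+\frac{uw}\e\Bigr)dx=\int_{\overline\Omega}w\,\alpha'(\eta)\,d\lambda\quad\text{for all }w\in H^1(\Omega)\cap L^\infty(\Omega).
\end{equation}
Comparing $\theta$ with a constant gives $\lambda(\overline\Omega)\le C$. Then $w=u$ gives $\int E[u]\,dx\le C$. Both constants are independent of $\e$.

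Next we take $w=1/(\eta+\tau)$ with $\tau>0$. Since $\alpha'(\eta)\le C\eta$, we get
\[
\int_\Omega\Bigl(\e|\nabla\log(\eta+\tau)|^2+\frac{1-\eta}{\e(\eta+\tau)}\Bigr)dx\le C .
\]
Letting $\tau\downarrow0$ shows that $\log\eta\in H^1(\Omega)$. So $\alpha'(\eta)>0$ $\Hn$-a.e.\ in $\overline\Omega$.

We now show that $\theta$ is $\cO$-valued. Let $\mathcal I$ be a component of $\R\setminus\cO$, let $\zeta\in C_c^\infty(\mathcal I)$, and put $\theta_\tau:=\theta+\tau\zeta(\theta)$. For small $|\tau|$, the map $s\mapsto s+\tau\zeta(s)$ is increasing and fixes $\cO$. By the coarea formula, the measure $\lambda$ associated with $\theta_\tau$ is $\int(1+\tau\zeta'(s))\lambda_s\,ds$, where
\[
\lambda_s:=|D\mathbf 1_{\{\theta>s\}}|+|\mathbf 1_{\{\theta>s\}}-\mathbf 1_{\{\gamma>s\}}|\,\Hn\res\Gamma .
\]
Thus $\mathcal F_\gamma^\e(\eta,\theta_\tau)$ is affine in $\tau$, and by local minimality it is constant. Hence $[\eta,\theta_\tau]$ is also a local minimizer for small $|\tau|$, and it satisfies \eqref{EL} with the same $\eta$. We subtract the two identities and use $\alpha'(\eta)>0$. This gives $\int\zeta'(s)\lambda_s\,ds=0$. Consequently $\lambda_s$ is the same measure for a.e.\ $s\in\mathcal I$.

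For two such levels $s<s'$, the sets $\{\theta>s'\}\subset\{\theta>s\}$ have the same reduced boundary in $\Omega$, up to an $\Hn$-null set. Being nested, they also have the same normals. So $\mathbf 1_{\{s<\theta\le s'\}}$ is constant in $\Omega$. The constant is not $1$, because the parts of $\lambda_s$ and $\lambda_{s'}$ on $\Gamma$ would then differ. Thus $\theta\notin\mathcal I$ a.e., and $\theta$ is $\cO$-valued.

In particular, $m:=|D\theta|$ is a $\Lambda$-measure. Transporting $[\eta,\theta]$ by the flow of $X\in C_c^\infty(\Omega)^N$ gives an $L^2$-continuous curve of competitors. The derivative of the energy along this curve is $\int\nabla X:dT$, so $\dv T=0$. Together with \eqref{EL}, this shows that $[u,m]$ is an $\e$-configuration in $\Omega$ with zero residuals. The remaining assertions follow from compactness in $BV(\Omega)$ and Theorem \ref{T2}. \qed

\end{document}
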